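\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\mypar}[1]{\paragraph{#1.}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}

\title{\bf Dvoretzky's Theorem Without Convexity,\\ and What Short Protocols Cannot Learn}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if an arbitrary measurable set occupies an $e^{-\delta n}$ fraction of the unit ball or sphere in $\RR^n$, then its projection onto a random subspace of dimension $\delta n$ contains the entire ball of radius $1-\eps$, except with exponentially small probability. Here $\delta>0$ depends only on $\eps$. For the convex hull of the set, this is Milman's form of Dvoretzky's theorem. We show that the convex hull is unnecessary.

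The proof rests on a structure theorem. Up to exponentially small mass, a random projection of a large set in Gaussian space onto linearly many dimensions is a mixture of log-concave distributions of nearly full covariance. In dimension $n/\mathrm{polylog}\,n$ it has an independent Gaussian summand, up to negligible statistical distance. The optimal lower bound of Chakrabarti and Regev for \textsc{Gap-Hamming-Distance} was derived from a statement of this kind about a single direction.

As a consequence, suppose that Alice holds a Gaussian vector $x$ and Bob holds a random projection $Q$ of rank $\delta n$. After exchanging $\delta n$ bits, they typically cannot rule out even one value of $Qx$ in the ball of radius $(1-\eps)\sqrt n$.
\end{abstract}

\section{Introduction}

A short communication protocol leaves each player's input inside a large set, about which little else is known. Lower bounds therefore call for theorems that hold for \emph{every} large set. For \textsc{Gap-Hamming-Distance}, Chakrabarti and Regev~\cite{CR} supplied such a theorem: if $A\subseteq\RR^n$ has Gaussian measure at least $e^{-\delta n}$, then almost every one-dimensional marginal of $A$ is close to a mixture of translated normal variables. In other words, $\delta n$ bits of information about a vector leave most of the noise in a random inner product intact.

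This paper studies linearly many inner products at once. In that regime the information available about the vector can exceed the number of inner products, and errors that are harmless in one direction add up.

\mypar{The Problem and the Main Result}
The most basic question about a projection is which points it contains. An arbitrary set can have holes at every scale, and removing a single fiber, a set of measure zero, puts a hole in a given projection. We show that one cannot do this for most projections while keeping even an exponentially small share of the volume. The formal statement is Theorem~\ref{thm:main}.

\begin{theorem}[Main Theorem, Informal]
If $A$ occupies an $e^{-\delta n}$ fraction of the unit ball or sphere, then its projection onto a random $\delta n$-dimensional subspace contains the centered ball of radius $1-\eps$, with probability $1-e^{-\delta n}$.
\end{theorem}

Equivalently, $A$ meets a random subspace of codimension $\delta n$, and also \emph{every} translate of it by a vector of length at most $1-\eps$. The radius cannot exceed $1$, and the other three parameters have the best possible order. The example $A=(1-2\eps)B^n$ shows this for the measure, and a half-ball shows it for the probability.

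Behind this result is a description of the projected measure, Theorem~\ref{thm:mixture}, which extends the theorem of Chakrabarti and Regev from one dimension to linearly many.

\mypar{Relation to Prior Work}
Milman's proof of Dvoretzky's theorem~\cite{Mil71,MS86} gives the conclusion of our main theorem for the convex hull of $A$. Bounded volume ratio suffices for proportional-dimensional Euclidean structure in convex bodies~\cite{Kas77,ST80}, and parts of this theory extend to quasi-convex bodies~\cite{GK94}. All of these results use a form of convexity to fill holes. For general sets, Fourier-analytic projection theorems give nonempty interior (see~\cite{Mat15}), but not a ball of this size. The theorem of Frankl and R\"odl~\cite{FR87} and the sampling theorems of Raz~\cite{Raz99} and Klartag and Regev~\cite{KR11} concern one prescribed configuration or section at a time. Work on Talagrand's convexity problem, such as~\cite{Song26}, looks for convex sets inside Minkowski sums of large sets.

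On the side of measures, typical marginals of a general distribution are close to Gaussian scale mixtures in weak metrics~\cite{Sud78,DF84,DHV06}. Meckes~\cite{Mec12} showed that the Gaussian approximation in this generality stops at dimension of order $\log n/\log\log n$. For log-concave measures, Klartag~\cite{Kla07} reached polynomial dimension in total variation. The chain-rule argument of~\cite{CR}, applied to $k$ directions, incurs an error in relative entropy proportional to $k$. This gives no control of total variation or of the support when $k$ is large. The later proofs of the \textsc{Gap-Hamming-Distance} bound~\cite{Vid12,She12,HLPS19} also address a single inner product or correlation. We know of no earlier result in linear dimension, for arbitrary sets, of either of the two kinds proved here.

\mypar{The Technique}
We factor the random projection into two stages. The first splits the coordinates into blocks of constant size and keeps one random direction in each. Within a block, the marginal of any square-integrable density is typically almost flat. We subtract its \emph{minimum} over an interval, which leaves a small nonnegative remainder. Repeating this in every block writes the projected measure, exactly, as a mixture of product distributions in which a few coordinates are frozen. The second stage is a projection that no small set of frozen coordinates can damage. Since every piece is nonnegative, the support of each piece lies in the projection of $A$. This gives a ball of constant radius, and a slicing argument raises the radius to $1-\eps$.

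The one-block estimate is a Gaussian version of the smoothing property of the Radon transform~\cite{Fal80}. The second stage is a standard Kashin-type argument~\cite{Kas77}. Decomposing into sources with few fixed coordinates is in the spirit of~\cite{GLMWZ}.

\mypar{Communication and Other Consequences}
Theorem~\ref{thm:comm} describes what Bob can know about $Qx$ after a two-way conversation of $\delta n$ bits. Its case of rank one recovers the linear lower bound of~\cite{CR}. Theorem~\ref{thm:summand} is a leftover hash lemma for Gaussian noise: a random projection of almost linear rank retains an independent Gaussian summand, even after a linear number of bits have leaked. Theorem~\ref{thm:vr} removes convexity from the projection form of the volume ratio theorem.

\mypar{What Remains Open}
We obtain a true Gaussian summand only up to dimension $n/\mathrm{polylog}\,n$. In linear dimension our noise is the image of a truncated Gaussian. We also do not settle the question in~\cite{CR} about a sharp correlation inequality for symmetric sets.

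\section{Freezing, Spreading, and the Main Theorem}

\subsection{Preliminaries}

We write $B^n$ for the Euclidean unit ball, $\sigma$ for the uniform measure on the sphere, and $\gamma^n$ for the standard Gaussian measure, with $\gamma=\gamma^1$. For a function, $\|f\|$ is the $L^2$ norm under Gaussian measure. \emph{Densities are always taken with respect to Gaussian measure}, unless stated otherwise. A \emph{mixture} is an integral against a nonnegative measure. Sets are Borel. The letter $C$ denotes absolute constants.

A $k\times n$ \emph{frame} is a matrix with orthonormal rows, and a \emph{random frame} is a Haar-distributed one. The product of any frame with an independent random frame on its right is a random frame. A $k\times n$ \emph{Gaussian matrix} $G$ has independent $N(0,1/n)$ entries. It factors as $G=TQ$, where $T=(GG^\top)^{1/2}$ and $Q$ is a random frame.

\begin{fact}[See \cite{Ball97,MS86,DS01}]\label{fact}
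Let $n\ge4$ and $s>0$.
\begin{enumerate}
\item For a unit vector $w$, we have $\sigma\{u\in\Sph^{n-1}:\ip{u,w}\ge s\}\le e^{-ns^2/2}$.
\item If $\sigma(\mathcal G)>4e^{-ns^2/4}$, then all but a $4e^{-ns^2/4}$ measure of $\Sph^{n-1}$ lies within distance $2s$ of $\mathcal G$.
\item With probability at least $1-2e^{-ns^2/2}$, all singular values of a $k\times n$ Gaussian matrix are within $\sqrt{k/n}+s$ of $1$.
\item $(2\pi e)^{n/2}/(C\sqrt n)\le\vol(\sqrt nB^n)\le(2\pi e)^{n/2}$. Hence the uniform distribution on a subset of $\sqrt nB^n$ of relative volume $v$ has density at most $C\sqrt n/v$.
\end{enumerate}
\end{fact}
We also use $\gamma^k\{|y|>s\}\le2^{k/2}e^{-s^2/4}$, which follows from $\int e^{|y|^2/4}\,d\gamma^k=2^{k/2}$.

\subsection{Freezing a Few Coordinates}

For a nonnegative $f\in L^2(\gamma^M)$ and $\theta\in\Sph^{M-1}$, let
\[
f_\theta(y)=\Exp_{x\sim\gamma^M}[\,f(x)\mid\ip{\theta,x}=y\,].
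\]
If $f$ is a density, then $f_\theta$ is the density of its marginal in direction $\theta$. Let $\cI$ be a finite family of disjoint bounded intervals of positive length. Let $\underline f_\theta$ equal the essential infimum of $f_\theta$ over $I$ on each $I\in\cI$, and zero outside these intervals. Thus $0\le\underline f_\theta\le f_\theta$ almost everywhere.

\begin{definition}
The pair $(M,\cI)$ is \emph{$\beta$-good} if every nonnegative $f\in L^2(\gamma^M)$ satisfies
\[
\Exp_{\theta\sim\sigma}\|f_\theta-\underline f_\theta\|^2\le\beta^2\|f\|^2 .
\]
An \emph{$\cI$-source} with \emph{frozen set} $J\subseteq[N]$ is a product distribution on $\RR^N$ whose coordinates in $J$ are constants, and whose other coordinates are each distributed as $\gamma$ conditioned on some interval of $\cI$.
\end{definition}

\begin{theorem}\label{thm:freeze}
Let $(M,\cI)$ be $\beta$-good with $\beta\le1$, let $N=\lfloor n/M\rfloor$, and let $0<\eta<1$. Let $X\in\RR^n$ have density $F$, and let $P$ be a random $N\times n$ frame. For almost every $P$, the law of $PX$ is the sum of a mixture of $\cI$-sources with at most $\eta N$ frozen coordinates and a nonnegative remainder. The expected mass of the remainder is at most
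\[
2^N\beta^{\eta N}\|F\| .
\]
(The decomposition uses auxiliary randomness, which is included in the expectation.)
\end{theorem}

\begin{proof}
Split the first $NM$ coordinates into $N$ blocks. Choose independent uniform $\theta_1,\dots,\theta_N\in\Sph^{M-1}$, and let $\Theta$ be the frame whose $j$th row is $\theta_j$ placed in block $j$. We realize $P$ as $\Theta U$, where $U$ is an independent random orthogonal matrix. Fix $U$. The first $NM$ coordinates of $UX$ have a density of norm at most $\|F\|$, which we again call $F$.

Let $H$ be a nonnegative function on $(\RR^M)^j$. For $x'\in(\RR^M)^{j-1}$ put $f=H(x',\cdot)$, and define
\[
(S^0_{\theta,y}H)(x')=\underline f_\theta(y),\qquad
(S^1_{\theta,y}H)(x')=f_\theta(y)-\underline f_\theta(y).
\]
Both are nonnegative functions on $(\RR^M)^{j-1}$, and both vanish when $H=0$. Their sum is the result of applying the linear map $f\mapsto f_\theta(y)$ in the last block. Conditional expectation contracts $L^2$, and $(M,\cI)$ is $\beta$-good. Integrating these two facts over $x'$ gives
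\begin{equation}\label{eq:step}
\Exp_\theta\int\|S^b_{\theta,y}H\|^2\,d\gamma(y)\le\beta^{2b}\|H\|^2\qquad(b=0,1).
\end{equation}

For $J\subseteq[N]$ with indicator vector $(b_1,\dots,b_N)$, and for $y\in\RR^N$, define the number
\[
F_J(y)=S^{b_1}_{\theta_1,y_1}\cdots S^{b_N}_{\theta_N,y_N}F .
\]
Summing over $b_1$, then $b_2$, and so on, and using the linearity of $f\mapsto f_\theta(y)$, we see that $\sum_JF_J$ is the density of $PX$. If $j\notin J$, then $F_J$ depends on $y_j$ only through the interval of $\cI$ that contains it, and vanishes if there is none. Therefore $F_J\,d\gamma^N$ is a mixture of $\cI$-sources with frozen set $J$.

The function to which the $j$th operator is applied does not depend on $(\theta_j,y_j)$. So $N$ applications of~\eqref{eq:step} give $\Exp_\Theta\|F_J\|^2\le\beta^{2|J|}\|F\|^2$, and the expected mass of $F_J$ is at most $\beta^{|J|}\|F\|$. Take the remainder to be the sum of the terms with $|J|>\eta N$.
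\end{proof}

\subsection{Spreading, and the Mixture Theorem}

The next lemma supplies a good pair. It is proved in Section~\ref{sec:gauss}.

\begin{lemma}\label{lem:flat}
For $M\ge12$ and $R=M^{1/8}$, the pair $(M,\{[-R,R]\})$ is $CM^{-1/8}$-good.
\end{lemma}

The frozen set depends on the mixture component, so the second projection has to tolerate all small sets simultaneously.

\begin{lemma}\label{lem:spread}
For every $\eps\in(0,\frac14]$ there is $\eta\in(0,1)$ such that the following holds for large enough $N$ and $k\le\eta N$. With probability at least $1-e^{-\eta N}$, a random $k\times N$ frame $H$ has the property that every matrix $W$ obtained from it by zeroing at most $\eta N$ columns satisfies
\begin{equation}\label{eq:W}
(1-\eps)I\preceq WW^\top\preceq I,\qquad W[-1,1]^N\supseteq\tfrac12\sqrt{\eta N}\,B^k .
\end{equation}
\end{lemma}

\begin{proof}
Let $H_J$ consist of the columns in $J$, where $|J|=\lfloor\eta N\rfloor$. Its operator norm is at most twice the maximum of $\ip{H^\top v,w}$ over $\frac14$-nets of unit vectors $v\in\RR^k$ and $w\in\RR^J$. Each net has at most $9^{\eta N}$ points, and $H^\top v$ is uniform on the sphere. By Fact~\ref{fact}(1), the probability that some $H_J$ has squared norm above $\eps$ is at most $\binom N{\lfloor\eta N\rfloor}9^{2\eta N}e^{-\eps N/8}$. For small $\eta$ this is at most $e^{-\eta N}$.

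Assume that no such $J$ exists. The first part of~\eqref{eq:W} is then immediate. For a unit vector $v$, let $w=H^\top v$. Fewer than $\eta N$ coordinates of $w$ exceed $(\eta N)^{-1/2}$ in absolute value. After deleting these and the zeroed coordinates, the squared length of $w$ is still at least $1-2\eps\ge\frac12$. Hence $\|W^\top v\|_1\ge\frac12\sqrt{\eta N}$. This is the support function of the convex set $W[-1,1]^N$, which proves the second part.
\end{proof}

\begin{theorem}[Mixture Theorem]\label{thm:mixture}
For every $\eps\in(0,\frac14]$ there are $\eta>0$ and $M_0$ such that the following holds whenever $M\ge M_0$, $N=\lfloor n/M\rfloor$ is large enough, and $k\le\eta N$. Let $X\in\RR^n$ have density $F$ with $\|F\|\le e^N$. With probability at least $1-2e^{-\eta N}$ over a random $k\times n$ frame $Q$, the law of $QX$ is the sum of a nonnegative remainder of mass at most $e^{-N}$ and a mixture of laws of vectors
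\[
z+W\xi .
\]
Here $z\in\RR^k$ is constant, $W$ satisfies~\eqref{eq:W}, and $\xi$ has $N$ independent coordinates, each distributed as $\gamma$ conditioned on $[-M^{1/8},M^{1/8}]$. Each such law is log-concave, with covariance at least $(1-\eps)^2I$.
\end{theorem}

\begin{proof}
Take $\eta$ from Lemma~\ref{lem:spread}. Choose $M_0$ so that, for $M\ge M_0$, the constant $\beta$ of Lemma~\ref{lem:flat} satisfies $2\beta^\eta\le e^{-3}$ and the coordinates of $\xi$ have variance at least $1-\eps$. Write $Q=HP$ with independent random frames of sizes $k\times N$ and $N\times n$.

The remainder in Theorem~\ref{thm:freeze} has expected mass at most $e^{-2N}$. So its mass is at most $e^{-N}$, except with probability $e^{-N}$. The matrix $H$ maps a source with frozen set $J$ to the law of $z+W\xi$, where $W$ is $H$ with the columns in $J$ zeroed. Lemma~\ref{lem:spread} gives~\eqref{eq:W}. Finally, linear images of log-concave measures are log-concave.
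\end{proof}

With $M=M_0$, the rank $k$, the logarithm of the permitted density, and both error exponents are all linear in $n$.

\subsection{Application to Projections: the Main Theorem}

We first extract a centered ball of constant radius.

\begin{lemma}\label{lem:ball}
There is an absolute $\rho\in(0,1)$ such that the following holds for large enough $n$ and $k\le\rho n$. If a compact set $A\subseteq B^n$ has relative volume at least $e^{-\rho n}$, then a $k\times n$ Gaussian matrix $G$ satisfies $GA\supseteq\rho B^k$ with probability at least $1-e^{-\rho n}$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $\sqrt nA$. By Fact~\ref{fact}(4), its density is at most $e^{2\rho n}$. Write $G=TQ$, and apply Theorem~\ref{thm:mixture} with $\eps=\frac14$ and $M=M_0$. For a suitable absolute $c>0$, the support of each component contains $z+2c\sqrt nB^k$. Since the remainder is nonnegative, almost every component is supported in the closed set $Q(\sqrt nA)$.

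For every $Q$ and small enough $\rho$,
\[
\Pr[\,|QX|>c\sqrt n\,]\le e^{2\rho n}\,2^{k/2}e^{-c^2n/4}<\tfrac14 .
\]
By the symmetry of $\xi$, we have $|z+W\xi|\ge|z|$ with probability at least $\frac12$. So components with $|z|\le c\sqrt n$ have positive weight, and $QA\supseteq cB^k$. By Fact~\ref{fact}(3), $T\succeq\frac12I$ except with exponentially small probability. Taking $\rho$ small completes the proof.
\end{proof}

To move this ball to a prescribed point, we apply the lemma inside a hyperplane section. Section~\ref{sec:red} proves that suitable sections exist.

\begin{lemma}\label{lem:slice}
Let $\eps\in(0,\frac12)$. For every small enough $s>0$ there is $\delta>0$ such that the following holds for large enough $n$. Let $A\subseteq B^n$ be compact, of relative volume at least $e^{-\delta n}$, and let $0\le t\le1-\eps$. For all but a $4e^{-ns^2/4}$ measure of $u\in\Sph^{n-1}$, there is $t'$ with $|t'-t|\le3s$ and $1-t'^2\ge\eps/2$ such that $A$ occupies at least an $e^{-\rho(n-1)}$ fraction of the section $\{x\in B^n:\ip{u,x}=t'\}$.
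\end{lemma}

\begin{theorem}[Main Theorem]\label{thm:main}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large enough $n$ and $k\le\delta n$. If $A\subseteq B^n$ and $\vol A\ge e^{-\delta n}\vol B^n$, then a random $k\times n$ frame $Q$ satisfies
\[
QA\supseteq(1-\eps)B^k
\]
with probability at least $1-e^{-\delta n}$.
\end{theorem}

\begin{proof}
We may assume that $\eps<\frac12$ and, by inner regularity, that $A$ is compact. Put $a=\rho\sqrt\eps/8$ and $\tau=a/4$, and fix $s\le\tau^2/4$ small enough for Lemma~\ref{lem:slice}. Let $G$ be a Gaussian matrix. We claim that there is $\kappa=\kappa(\eps)>0$ such that, for all small enough $\delta$ and each fixed $y\in(1-\eps)B^k$,
\begin{equation}\label{eq:local}
\Pr[\,GA\supseteq y+2\tau^2B^k\,]\ge1-e^{-\kappa n}.
\end{equation}

By rotation invariance, take $y=te_1$ with $t\ge0$. Let $g$ be a $1\times n$ Gaussian matrix and $G'$ an independent $k\times n$ one. With $D=\mathrm{diag}(\tau,1,\dots,1)$, we can realize $G$ by
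\[
Gx=\sqrt{1-\tau^2}\,\ip{g,x}\,e_1+DG'x .
\]
Put $u=g/|g|$. Except with exponentially small probability, $\bigl||g|-1\bigr|\le s$ and Lemma~\ref{lem:slice} supplies a height $t'$. Fix such a $g$, and let $A'=\{x\in A:\ip{u,x}=t'\}$.

The set $A'-t'u$ lies in a ball of radius $r'=\sqrt{1-t'^2}\ge\sqrt{\eps/2}$ in $u^\perp$, and has relative volume at least $e^{-\rho(n-1)}$ there. On $u^\perp$, the matrix $G'$ is $\sqrt{1-1/n}$ times a Gaussian matrix. By Lemma~\ref{lem:ball}, except with probability $e^{-\rho(n-1)}$,
\[
G'(A'-t'u)\supseteq\tfrac12\rho r'B^k\supseteq2aB^k .
\]
Also $|G'u|\le a$, except with probability $2^{k/2}e^{-a^2n/4}$. When both events hold, $G'A'\supseteq aB^k$, and hence $DG'A'\supseteq4\tau^2B^k$. On $A'$ the inner product $\ip{g,x}$ is the constant $|g|t'$, and
\[
\bigl|\sqrt{1-\tau^2}\,|g|\,t'-t\bigr|\le\tau^2+4s\le2\tau^2 .
\]
This proves~\eqref{eq:local}.

The ball $(1-\eps)B^k$ has a $2\tau^2$-net of at most $(1+\tau^{-2})^k$ points. For small $\delta$, a union bound gives $GA\supseteq(1-\eps)B^k$ with probability at least $1-e^{-\kappa n/2}$. Finally, $G=TQ$ with $T\preceq(1+\eps)I$, except with exponentially small probability. Then $QA\supseteq(1-2\eps)B^k$, and we rescale $\eps$.
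\end{proof}

\section{An Inequality for Random Marginals in Gaussian Space}\label{sec:gauss}

It remains to produce good pairs. Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. For $f\in L^2(\gamma^M)$, let $f^{=d}$ be its Hermite component of degree $d$. Expand
\[
f_\theta=\sum_{d\ge0}a_d(\theta)h_d,\qquad a_d(\theta)=\Exp_{x\sim\gamma^M}[f(x)h_d(\ip{\theta,x})].
\]
The coefficient $a_0$ is the mean of $f$. Put $\lambda_d=\Exp_\theta|\ip{\theta,e_1}|^d$.

\begin{lemma}\label{lem:hermite}
For all $d\ge 1$, we have $\Exp_\theta a_d(\theta)^2\le\lambda_d\|f^{=d}\|^2$.
\end{lemma}

\begin{proof}
The function $h_d(\ip{\theta,\cdot})$ lies in the degree-$d$ Hermite space. Its inner product with $h_d(\ip{\theta',\cdot})$ is $\ip{\theta,\theta'}^d$. So for every $\phi\in L^2(\sigma)$, the Cauchy--Schwarz inequality gives
\[
\Bigl(\Exp_\theta\phi(\theta)a_d(\theta)\Bigr)^2
\le\|f^{=d}\|^2\Exp_{\theta,\theta'}\bigl[\phi(\theta)\phi(\theta')\ip{\theta,\theta'}^d\bigr]
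\le\|f^{=d}\|^2\,\lambda_d\Exp_\theta\phi(\theta)^2 .
\]
The last step uses $|\phi(\theta)\phi(\theta')|\le\frac12(\phi(\theta)^2+\phi(\theta')^2)$. Now take $\phi=a_d$.
\end{proof}

\subsection{Large Blocks}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Let $b_d=\sup_{|y|\le R}h_d(y)^2$. For $0<r<1$, Mehler's formula reads
\[
\sum_dr^dh_d(y)^2=(1-r^2)^{-1/2}e^{ry^2/(1+r)} .
\]
Hence $b_d\le r^{-d}(1-r^2)^{-1/2}e^{rR^2}$. For $0<s<1$, the choice $r=\sqrt s$ gives
\[
\sum_{d\ge1}s^db_d\le\frac{\sqrt s}{1-\sqrt s}\,(1-s)^{-1/2}e^{\sqrt sR^2}
\le2\sqrt s\,(1-s)^{-3/2}e^{\sqrt sR^2}.
\]
The Lebesgue density of $s=|\ip{\theta,e_1}|$ is at most $\sqrt M(1-s^2)^{(M-3)/2}$. For $M\ge12$,
\[
(1-s)^{-3/2}(1-s^2)^{(M-3)/2}\le3(1-s^2)^{(M-6)/2}\le3e^{-Ms^2/4}.
\]
Substituting $u=\sqrt Ms$ and $R^2=M^{1/4}$, we obtain
\[
\sum_{d\ge1}\lambda_db_d\le6M^{-1/4}\int_0^\infty\sqrt u\,e^{\sqrt u-u^2/4}\,du\le CM^{-1/4}.
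\]

Let $\omega(\theta)=\sum_{d\ge1}|a_d(\theta)|\sqrt{b_d}$. It bounds $|f_\theta-a_0|$ almost everywhere on $[-R,R]$. By Lemma~\ref{lem:hermite} and the Minkowski and Cauchy--Schwarz inequalities,
\[
\Bigl(\Exp_\theta\omega^2\Bigr)^{1/2}\le\sum_{d\ge1}\sqrt{\lambda_db_d}\,\|f^{=d}\|\le CM^{-1/8}\|f\| .
\]
Inside $[-R,R]$ we have $f_\theta-\underline f_\theta\le2\omega$, and outside it we have $f_\theta\le|f_\theta-a_0|+a_0$. Therefore
\[
\|f_\theta-\underline f_\theta\|\le2\omega+\|f_\theta-a_0\|+\sqrt2\,e^{-R^2/4}\|f\| .
\]
Lemma~\ref{lem:hermite} also gives $\Exp_\theta\|f_\theta-a_0\|^2\le\lambda_1\|f\|^2\le M^{-1/2}\|f\|^2$. Combining these bounds proves the lemma.
\end{proof}

\subsection{Short Intervals}

If we allow short intervals, then blocks of size three suffice. Let $1/\ell$ be a positive integer, and let $\cI_\ell$ be the partition of $[-1/\ell,1/\ell)$ into intervals of length $\ell$.

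\begin{lemma}\label{lem:short}
The pair $(3,\cI_\ell)$ is $3\ell$-good.
\end{lemma}

\begin{proof}
On $\Sph^2$ a coordinate is uniform in $[-1,1]$, so $\lambda_d=1/(d+1)$. Since $h_d'=\sqrt d\,h_{d-1}$, Lemma~\ref{lem:hermite} gives
\[
\Exp_\theta\|f_\theta'\|^2=\sum_dd\,\Exp_\theta a_d^2\le\|f\|^2 .
\]
On $I\in\cI_\ell$ we have $(f_\theta-\underline f_\theta)^2\le\ell\int_I(f_\theta')^2\,dy$. The Gaussian weight varies on $I$ by a factor of at most $e$. So the intervals contribute at most $e\ell^2\|f_\theta'\|^2$ to $\|f_\theta-\underline f_\theta\|^2$.

The recurrence $yh_d=\sqrt{d+1}\,h_{d+1}+\sqrt d\,h_{d-1}$ implies $\|yf_\theta\|^2\le4\|f_\theta'\|^2+2\|f_\theta\|^2$. The region $|y|\ge1/\ell$ contributes at most $\ell^2$ times this quantity. The total expectation is at most $(e+6)\ell^2\|f\|^2\le9\ell^2\|f\|^2$.
\end{proof}

\section{Reductions, Related Results and Generalizations}\label{sec:red}

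We begin with the slicing lemma, which completes the proof of the main theorem.

\begin{proof}[Proof of Lemma~\ref{lem:slice}]
Put $b=\eps s^2/100$, $\delta=b/2$, and $r^2=1-t^2\ge\eps$. Consider the slabs $L(u,w)=\{x:|\ip{u,x}-t|\le w\}$.

At least half of $A$ lies outside $e^{-2\delta}B^n$. Such a point $x$ belongs to $L(u,b)$ whenever $\ip{u,x/|x|}\in[t,t+b]$. For large $n$, this event has probability at least $b(r^2-3b)^{n/2}$ over $u$. Thus
\[
\Exp_u\vol(A\cap L(u,b))\ge V:=\tfrac b2\,e^{-\delta n}(r^2-3b)^{n/2}\vol B^n .
\]
On the other hand, $B^n\cap L(u,b)$ always lies in a ball of radius $\sqrt{r^2+2b}$. So the set $\mathcal G$ of directions with $\vol(A\cap L(u,b))\ge V/2$ satisfies
\[
\sigma(\mathcal G)\ge\tfrac b4\,e^{-\delta n}(1-5b/\eps)^{n/2}>4e^{-ns^2/4}.
\]

By Fact~\ref{fact}(2), all but a $4e^{-ns^2/4}$ measure of directions $u$ are within $2s$ of $\mathcal G$. For these, $\vol(A\cap L(u,3s))\ge V/2$. By Fubini's theorem, the section of $A$ at some height $t'$ with $|t'-t|\le3s$ has $(n-1)$-dimensional volume at least $V/(12s)\ge V$.

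The corresponding section of $B^n$ has radius $r'$, where $\eps/2\le r'^2\le r^2+6s$. Since $\vol B^{n-1}\le\sqrt n\vol B^n$, the fraction occupied by $A$ is at least
\[
\frac{b\,r'}{2\sqrt n}\,e^{-\delta n}(1-9s/\eps)^{n/2}.
\]
This exceeds $e^{-\rho(n-1)}$ when $s$ is small and $n$ is large.
\end{proof}

\begin{corollary}\label{cor:forms}
Theorem~\ref{thm:main} also holds for $A\subseteq\Sph^{n-1}$ with $\sigma(A)\ge e^{-\delta n}$. For $A\subseteq\RR^n$ with $\gamma^n(A)\ge e^{-\delta n}$, it holds with the conclusion $QA\supseteq(1-\eps)\sqrt nB^k$.
\end{corollary}

\begin{proof}
Any $(n-2)\times n$ frame maps $\sigma$ to the uniform measure on $B^{n-2}$. For the sphere, factor $Q$ through such a frame and apply the theorem in dimension $n-2$.

For Gaussian space, let $\delta_1$ be the constant of the theorem and put $\tau=\delta_1/3$. If $\delta\le\tau$ is small enough, then at least half of the measure of $A$ lies in the shell $\bigl||x|^2-n\bigr|\le\tau n$. By Fact~\ref{fact}(4), this part has relative volume at least $\frac12e^{-(\delta+\tau)n}\ge e^{-\delta_1n}$ in the ball of radius $\sqrt{(1+\tau)n}$.
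\end{proof}

\subsection{Arbitrary Volume Ratio}

For much smaller sets, the projection still contains a ball, and its dimension does not depend on the volume.

\begin{theorem}\label{thm:vr}
There are absolute constants $c,C>0$ such that the following holds for large enough $n$, all $k\le cn$ and all $0<v\le\frac12$. If $A\subseteq B^n$ and $\vol A\ge v^n\vol B^n$, then $QA$ contains a ball of radius $v^C$ with probability at least $1-e^{-cn}$.
\end{theorem}

\begin{proof}
Replace $A$ by a compact subset of at least half its volume, and let $X$ be uniform on $\sqrt nA$. By Fact~\ref{fact}(4), its density $F$ satisfies $\|F\|^2\le\sup F\le v^{-2n}$.

Let $N=\lfloor n/3\rfloor\ge n/4$, and take $\eta$ from Lemma~\ref{lem:spread} with $\eps=\frac14$. Choose $\ell\ge v^{O(1)}$, with $1/\ell$ an integer, such that $2(3\ell)^\eta v^{-4}\le e^{-2}$. By Lemma~\ref{lem:short}, the remainder in Theorem~\ref{thm:freeze} has expected mass at most $e^{-2N}$. So the mixture has positive mass, except with probability $e^{-2N}$.

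Write $Q=HP$ as before. The closed set $Q(\sqrt nA)$ then contains a translate of $W[-\ell/2,\ell/2]^N$. By~\eqref{eq:W}, this contains a ball of radius $\frac\ell4\sqrt{\eta N}\ge v^C\sqrt n$.
\end{proof}

\subsection{An Independent Gaussian Summand}

For a random vector $Y\in\RR^k$, let $\Delta_v(Y)$ be the infimum of the statistical distance between $Y$ and $Z+\sqrt v\,g$, over all $Z$ independent of $g\sim\gamma^k$. This quantity is convex under mixtures and does not increase when an independent vector is added to $Y$. If $TT^\top\succeq cI$, then $\Delta_{cv}(TY)\le\Delta_v(Y)$.

We use one result of Bobkov, Chistyakov and G\"otze~\cite[Theorem 1.1]{BCG19}. Suppose that $\zeta$ has mean $0$, variance $1$, finite $\chi^2$-divergence from $\gamma$, and $\Exp e^{t\zeta}<e^{t^2}$ for all $t\ne0$. Then the normalized sum of $m$ independent copies of $\zeta$ has $\chi^2$-divergence $O(1/m)$ from $\gamma$.

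\begin{theorem}\label{thm:summand}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large enough $n$ and $k\le n/\log^{16}n$. If $X\in\RR^n$ has density at most $e^{\delta n}$, then
\[
\Exp_Q\Delta_{1-\eps}(QX)\le\exp\bigl(-\tfrac13\log^{5/4}n\bigr).
\]
\end{theorem}

\begin{proof}
We assume $\eps\le\frac14$ and prove the bound with $(1-\eps)^4$ in place of $1-\eps$. Take $\eta$ from Lemma~\ref{lem:spread}, and put $L=\lceil\log^5n\rceil$.

First consider a vector $Y$ in dimension $d=\Theta(n/L^2)$ whose density has norm at most $e^{\lfloor d/L\rfloor}$. Apply Theorem~\ref{thm:mixture} with $M=L$. Replacing $\xi$ by a standard Gaussian vector costs at most $2ne^{-L^{1/4}/2}$ in statistical distance, and turns $W\xi$ into a Gaussian of covariance at least $(1-\eps)I$. So for a random $k\times d$ frame $Q'$,
\begin{equation}\label{eq:near}
\Exp_{Q'}\Delta_{1-\eps}(Q'Y)\le3ne^{-L^{1/4}/2}.
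\end{equation}

We now reduce to this case. Apply Theorem~\ref{thm:freeze} and Lemma~\ref{lem:flat} with frozen fraction $\eta\eps/2$, a large constant $M$, and $\delta=1/(2M)$. Up to expected mass $e^{-2N}$, the law of $PX$ is a mixture of sources. Their unfrozen coordinates are truncated Gaussians of variance at least $1-\eps$.

Let $N'=\lfloor N/L^2\rfloor$. Let $\Sigma$ be the $N'\times N$ frame that takes normalized sums over disjoint groups of $L^2$ coordinates. Write $Q=H\Sigma P$, with $H$ an independent random $k\times N'$ frame.

Fix a source. At most $\eta N'$ groups contain more than $\eps L^2$ frozen coordinates. Let $K$ be the set of the other groups, and select $m=\lceil(1-\eps)L^2\rceil$ unfrozen coordinates from each. The image of the source under $\Sigma$ is then $Z+\alpha Y$, where $Z$ and $Y$ are independent and $\alpha^2\ge(1-\eps)^2$. The vector $Y\in\RR^K$ has independent coordinates, each a normalized sum of $m$ standardized truncated Gaussians.

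A symmetrically truncated Gaussian has moment generating function at most $e^{t^2/2}$, and ours has variance above $\frac12$. So the cited theorem applies, and the density of $Y$ has squared norm at most $(1+O(1/m))^{|K|}$. Hence~\eqref{eq:near} holds for $Y$.

Finally, write $H_K=TQ'$ with $T=(H_KH_K^\top)^{1/2}$. By rotation invariance in $\RR^K$, the matrix $Q'$ is a random frame. By Lemma~\ref{lem:spread}, $T^2\succeq(1-\eps)I$ except with probability $e^{-\eta N'}$. Averaging over the sources, which are independent of $H$, finishes the proof.
\end{proof}

In particular, let $X\sim\gamma^n$, and reveal any $\delta n/2$ bits of information about $X$ that do not depend on $Q$. Except with exponentially small probability, the conditional density is at most $e^{\delta n}$. So $QX$ keeps an independent Gaussian summand of variance $1-\eps$, up to negligible error.

\subsection{Communication Problems with Many Inner Products}

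Because the exceptional sets in Theorems~\ref{thm:mixture} and~\ref{thm:main} are exponentially small, the information may also depend on $Q$ through a two-way conversation.

\begin{theorem}\label{thm:comm}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large enough $n$ and $k\le\delta n$. Give Alice $x\sim\gamma^n$ and Bob an independent random $k\times n$ frame $Q$. Let them run any measurable deterministic protocol of at most $\delta n$ bits. With probability at least $1-e^{-\delta n}$:
\begin{enumerate}
\item every $y\in(1-\eps)\sqrt nB^k$ equals $Qx'$ for some $x'$ such that $(x',Q)$ produces the same transcript as $(x,Q)$;
\item conditioned on $Q$ and the transcript, the law of $Qx$ is, up to mass $e^{-\delta n}$, a mixture of log-concave distributions of covariance at least $(1-\eps)I$.
\end{enumerate}
For a randomized protocol, the same holds after conditioning on the coins.
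\end{theorem}

\begin{proof}
The protocol partitions the inputs into at most $2^{\delta n}$ rectangles $A\times B$. Given $Q$ and the rectangle, $x$ is distributed as $\gamma^n$ conditioned on $A$.

By Corollary~\ref{cor:forms} and Theorem~\ref{thm:mixture} with $M=M_0$, there is $\delta_1=\delta_1(\eps)>0$ with the following property. If $\gamma^n(A)\ge e^{-\delta_1n}$ and $k\le\delta_1n$, then both conclusions hold for all but an $e^{-\delta_1n}$ measure of frames. Each rectangle therefore contributes at most $e^{-\delta_1n}$ to the failure probability, whether or not $A$ is that large. Take $\delta=\delta_1/2$.
\end{proof}

\begin{remark}
For $k=1$, put $Y=Qx$. Part~(2) shows that the conditional variance of $Y$ has expectation at least $1-2\eps$. So any output $o\in\{-1,1\}$ satisfies $\Exp[oY]\le\sqrt{2\eps}$. An output that equals the sign of $Y$ with probability $0.99$ has $\Exp[oY]\ge\sqrt{2/\pi}-0.2>\frac12$. Taking $\eps=\frac18$, we see that computing this sign needs $\Omega(n)$ bits. The standard reduction through $O(n)$ shared random hyperplanes then gives the lower bound of~\cite{CR} for \textsc{Gap-Hamming-Distance}.
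\end{remark}

\end{document}
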